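# Clustering Cost and Spanning Trees of Metric Data Streams in Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We give one-pass streaming algorithms that estimate, within a constant factor, the cost of uniform facility location and of the minimum spanning tree (MST) of $n$ points in an arbitrary metric space. The points are inserted in arbitrary order, and the algorithms store $\mathrm{poly}(\log n\Delta)$ points and words, where $\Delta$ is the aspect ratio. A summary of similar size, independent of $k$, estimates the $k$-median or $k$-means cost for all $k$ at once, within a factor $O(1/\epsilon)$ and with $1+\epsilon$ slack in the number of centers. These guarantees hold for every sliding window. For facility location and MST on arbitrarily ordered streams, even in high-dimensional Euclidean space, previous one-pass algorithms either used $n^{\Omega(1)}$ space or lost a nearly logarithmic factor. For streams in $[\Delta]^d$ with arbitrary deletions, we approximate the MST within $1+O(\log\alpha/\alpha)$ using $\alpha\ge2$ passes and $\mathrm{poly}(\alpha d\log\Delta)$ bits.

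# 1 Introduction

A streaming algorithm must answer questions about its input from a small summary. For streams of points in $[\Delta]^d$, the goal since the work of Indyk [Ind04] has been a summary of $\mathrm{poly}(d\log\Delta)$ bits, which is polynomial in the size of one point. Early algorithms either lost logarithmic factors in the approximation or used space exponential in $d$.

Braverman, Frahling, Lang, Sohler and Yang [BFL+17] avoided both losses for $k$-median. They maintain a coreset in $k\epsilon^{-2}\mathrm{poly}(d\log\Delta)$ space. The factor $k$ is unavoidable if the centers must be reported. Often, however, the number of clusters is large or unknown, and the first question is how well the data can be clustered at all. Two standard measures are the cost of uniform facility location, which puts a price on each center, and the cost of the MST, which underlies single-linkage clustering. Czumaj et al. [CFJ+22] identify constant-factor approximation of such problems in $\mathrm{poly}(d\log\Delta)$ space as a major open problem. They point out that [BFL+17] answers it only for small $k$.

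In this paper we solve this problem for facility location and MST on insertion-only streams and sliding windows. The solution uses no Euclidean structure and works in every metric space.

## 1.1 Our Results

The input is a sequence of at most $n$ points whose non-zero distances lie in $[1,\Delta]$. An algorithm may store points and evaluate distances between the points it holds. A *window* is a set of consecutive points, for example the whole stream. It is queried right after its last point arrives, and its first position is specified only then.

For a constant $z\ge1$ let $\mathrm{cost}(P,F)=\sum_{p\in P}\mathrm{dist}(p,F)^z$, and define
$$\mathrm{OPT}_k(P)=\min_{F\subseteq P,\ |F|\le k}\mathrm{cost}(P,F),\qquad \mathrm{FL}_f(P)=\min_{F\subseteq P}\big(f|F|+\mathrm{cost}(P,F)\big).$$
Thus $z=1$ gives $k$-median and facility location, and $z=2$ gives $k$-means. Allowing centers outside $P$ changes these values by a factor of at most $2^z$.

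**Theorem 1.1** (Clustering). *Fix $\epsilon\in(0,1)$ and $f>0$. There is a one-pass algorithm for insertion-only streams in any metric space that stores $\mathrm{poly}(\epsilon^{-1}\log n\Delta)$ points and words. With probability at least $1-1/n$, for every window $P$ it returns*

*(a) an $O(1)$-approximation of $\mathrm{FL}_f(P)$, and*

*(b) for every $k\le n$, a value $E_k$ with $\mathrm{OPT}_{\lceil(1+\epsilon)k\rceil}(P)\le E_k\le O(1/\epsilon)\cdot\mathrm{OPT}_k(P)$.*

**Theorem 1.2** (Spanning Trees). *There is a one-pass algorithm for insertion-only streams in any metric space that stores $\mathrm{poly}(\log n\Delta)$ points and words. With probability at least $1-1/n$, it returns an $O(1)$-approximation of $\mathrm{MST}(P)$ for every window $P$.*

The proofs are in Sections 3.3 and 4.3. The hidden constants depend only on $z$, and update and query times are polynomial in the space. Theorem 1.2 also gives constant-factor estimates for the shortest tour and the minimum Steiner tree.

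The table compares one-pass results for arbitrary arrival order. The earlier algorithms also allow arbitrary deletions, but to our knowledge nothing better was known without deletions.

| Problem | Metric | Factor | Space | Source |
|---|---|---|---|---|
| Facility location | $\ell_2$ | $O(d/\log d)$ | $\mathrm{poly}(d\log\Delta)$ | [CFJ+22] |
| | $\ell_2$ | $O(1/\delta)$ | $\tilde O(n^\delta)$ | [CFJ+22] |
| | any | $O(1)$ | polylog | Theorem 1.1 |
| MST | $\ell_1,\ell_2$ | $\tilde O(\log n)$ | polylog | [CJLW22] |
| | $\ell_2$ | $\tilde O(1/\delta^2)$ | $n^{O(\delta)}$ | [CCJ+23] |
| | any | $O(1)$ | polylog | Theorem 1.2 |

A constant factor is the best one can expect. In one pass, $\Omega(\sqrt n)$ space is needed to beat $1.085$ for facility location, even without deletions [CFJ+22], and to beat $1.10$ for MST [CCJ+23]. Some slack in $k$ is also necessary. Without it, the estimate would reveal whether there are at most $k$ distinct points, which takes $\Omega(k)$ bits by a reduction from indexing.

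Our analysis also applies to the dynamic model of [BFL+17] if more than one pass is allowed.

**Theorem 1.3** (Dynamic Streams). *For every integer $\alpha\ge2$ there is an $\alpha$-pass algorithm for streams of insertions and deletions in $[\Delta]^d$ that uses $\mathrm{poly}(\alpha d\log\Delta)$ bits. With probability at least $0.9$, it approximates the Euclidean MST cost within a factor $1+O(\log\alpha/\alpha)$.*

The previous bound was $1+O(\log\alpha/(\delta\alpha))$ in $n^{O(\delta)}d^{O(1)}$ space [CCJ+23]. The proof is in Section C.

## 1.2 Our Techniques

Both costs can be approximated by sums of terms that depend on neighborhoods of points. With two passes, one samples a point and then collects its neighborhood. With one pass, a sampled point sees only the neighbors that arrive after it. Earlier algorithms use geometric hashing to sample a point together with its neighbors, and they pay for this in the approximation or in the space.

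Our first idea is to work with the one-sided view. Any function $\Phi$ with $\Phi(\emptyset)=0$ satisfies
$$\Phi(p_1,\dots,p_n)=\sum_i\big[\Phi(p_i,\dots,p_n)-\Phi(p_{i+1},\dots,p_n)\big].$$
The telescope sum of [BFL+17] runs over grid levels. This one runs over time, as in the frequency moment estimator of [AMS99], so the $i$-th term depends only on $p_i$ and later points. We choose functions $\Phi$ that count something, namely cluster representatives or connected components. The $i$-th term is then 1 minus the number of counted objects that $p_i$ makes redundant. A sampled point keeps short lists of its later neighbors and subtracts only what those lists certify. The resulting error is one-sided.

It remains to show that short lists are enough. For clustering, we choose representatives at one radius and cancel them at a radius 16 times smaller. A list overflows only where the optimal solution is expensive, and few representatives can be close to such a place. The total error is therefore negligible.

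For the MST, lists must reach far beyond the scale being examined, and overflow is not negligible. Following [CCJ+23], each sampled point uses the largest radius whose neighborhood fits in memory. Their analysis gives a constant factor when neighborhoods of size $n^{\Omega(1)}$ can be stored. Our second idea is a packing lemma (Lemma 4.1) showing that polylogarithmic size suffices. Its proof charges each crowded place to a piece of the optimal tree that is not crowded at any smaller scale. Such a piece exists by a covering argument of the kind used for the Hardy–Littlewood maximal inequality.

## 1.3 Related Work

In low dimension, $(1+\epsilon)$-approximations in dynamic streams are known for $k$-median [FS05] and MST [FIS08]. The coreset of [BFL+17] was extended to $k$-means in [HSYZ18]. Clustering has also been studied in general metric streams [COP03] and on sliding windows [BLLM16, WZZ23]. All of these clustering algorithms use space at least linear in $k$. For facility location, [CFJ+22] obtain a constant factor in $\mathrm{poly}(d\log\Delta)$ space if there are two passes or the order is random.

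Streams that list the entries of a distance matrix behave differently: there a constant factor for MST needs $\Omega(n)$ space [CKT22]. Deletions can also matter. The diameter is easy to approximate under insertions, but a constant factor needs polynomial space in dynamic streams [KPSW25, PSW26].

We use several known ideas:

- Sampling items that survive the rest of the stream appears in [CJMM17, CVM22], and the bound on survivors is the usual one for random priorities [BDM02].
- Our clustering analysis uses the radii of Mettu and Plaxton [MP03, BCIS05]. Opening facilities at local minima of random labels appears in [GLS06, CGJ+24].
- The passage from facility location to $k$-median follows Jain and Vazirani [JV01].
- Estimating the MST by counting components is due to [CRT05, CS09].

# 2 Preliminaries

The stream $p_1,p_2,\dots$ is fixed in advance, and $n\ge2$ is an upper bound on its length. Put $L=\lceil20\log_2(2n\Delta)\rceil$. A word has $O(L)$ bits. We identify a point with its position, so two points may be at distance 0.

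We write $B(x,r)$ for the closed ball. A set is *$\sigma$-separated* if its pairwise distances exceed $\sigma$. Shortcutting a doubled spanning tree shows that
$$\text{every $\sigma$-separated subset of $P$ has at most }\max\big(1,\ 2\,\mathrm{MST}(P)/\sigma\big)\text{ points.}\tag{1}$$

**Definition of labels.** On arrival, each point $p$ receives an independent uniform *label* $u_p\in(0,1)$. Its *class* is the integer $j\ge0$ with $2^{-j-1}<u_p\le2^{-j}$. Labels are compared only with each other and with numbers that do not depend on the labels. A run has $O(n^2L)$ possible comparisons, so with probability at least $1-2^{-L}$ the first $O(L)$ bits of the labels decide all of them. We therefore treat labels as real numbers.

The following lemma is proved in Section A.

**Lemma 2.1.** *With probability at least $1-n^{-7}/500$ the labels are* good*, in the following sense. All classes are less than $L$. Moreover, for every ball $B$ centered at a stream point, every time $t$ and every $j$, the set $B\cap\{p_1,\dots,p_t\}$ has at most $L$ points of class $j$ that are not followed in this set by a point of higher class.*

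## 2.1 Outline

Section 3 presents the sampling framework and the clustering algorithm. Section 4 treats the MST, and Section 5 concludes. The remaining proofs are in Sections A–C.

# 3 Estimating the Clustering Cost

## 3.1 The Sampling Framework

A *killing rule* decides, from two points and their labels, whether the later point kills the earlier one. A point is *alive* until some point kills it, and it stays dead even if its killer dies. For a window $P=\{p_a,\dots,p_t\}$, let $T$ be the set of its points that are alive at time $t$. Let $T_{\max}$ be the largest number of its points that are alive simultaneously at any time in $[a,t]$.

A *probe* at $q$ is a deterministic data structure that starts when $q$ arrives and sees all later points with their labels. It reports a value $g(q)\in[-A,A]$.

Our probes consist mainly of *lists*. A list holds the alive points later than $q$ that satisfy a given condition on their class and their distance to $q$. When a point $p$ arrives, the list drops the members that $p$ kills and adds $p$ if it qualifies. If the size ever exceeds a capacity $M$, the list *overflows* and is discarded permanently.

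**Algorithm 1** Sample$(\gamma,A)$: estimate $\sum_{q\in T}g(q)$, for $\gamma\le1\le A$.

> **Initialization:** Let $\kappa=\lceil48L(A/\gamma)^2\rceil$. For each rate $\pi\in\{1,\frac12,\dots,2^{-L}\}$ set $S_\pi\leftarrow\emptyset$ and $e_\pi\leftarrow0$.
>
> **Update$(p)$:** For each rate $\pi$:
> 1. Remove from $S_\pi$ the probes at points killed by $p$, and show $p$ to the others.
> 2. With probability $\pi$, add a probe at $p$ to $S_\pi$.
> 3. If $|S_\pi|>\kappa$, evict the earliest probe and set $e_\pi$ to its position.
>
> **Query$(a)$:** Take the largest $\pi$ with $e_\pi<a$, and fail if there is none. Return $\pi^{-1}\sum g(q)$, summed over the probes of $S_\pi$ at positions at least $a$.

**Lemma 3.1.** *Fix the labels and a window. With probability at least $1-2^{-L}$, Algorithm 1 returns $\sum_{q\in T}g(q)$ up to additive error $\gamma T_{\max}$. It holds $O(L^2A^2/\gamma^2)$ probes.*

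The proof is in Section A.

## 3.2 An Offline Estimator

Fix a window $P$ and a price $f$. Give each point the radius $r(p)=(fu_p)^{1/z}$.

**Definition 3.2.** *A point $q$* dominates *$p$ if $u_q<u_p$ and $\mathrm{dist}(p,q)\le r(p)$. It* tightly dominates *$p$ if in addition $\mathrm{dist}(p,q)\le r(p)/16$. A point is killed by every later point that dominates it. Let $\Psi$ be the number of points of $T$ that no point of $T$ tightly dominates, and let $\psi=\mathbb E\Psi$.*

We compare $\Psi$ with two other quantities. Let $\Lambda$ be the set of *leaders*, the points of $P$ that no point of $P$ dominates. For non-empty $F\subseteq P$, call $p\in P$ *far* if $\mathrm{dist}(p,F)>r(p)/32$. Let $W(F)$ be $|F|$ plus the number of far points. A point is far exactly when $u_p<32^z\,\mathrm{dist}(p,F)^z/f$, so
$$\mathbb E\,W(F)\le|F|+32^z\,\mathrm{cost}(P,F)/f.\tag{2}$$

**Lemma 3.3.** *For every $F$ we have $|\Lambda|\le\Psi\le W(F)$.*

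*Proof.* Every leader is alive and is counted by $\Psi$. Suppose two counted points $p,q$ are not far and have the same nearest center, and let $u_q<u_p$. Then $\mathrm{dist}(p,q)\le r(p)/32+r(q)/32\le r(p)/16$. So $q$ tightly dominates $p$, a contradiction. □

The next two lemmas are proved in Section A. The second is the rounding argument of [JV01].

**Lemma 3.4.** *$\mathbb E\,\mathrm{cost}(P,\Lambda)\le c_zf\,\mathbb E|\Lambda|$, where $c_z=e(2z+1)^z$.*

**Lemma 3.5.** *If $F\subseteq P$ is a random non-empty set and $k\ge\mathbb E|F|$ is an integer, then $\mathrm{OPT}_k(P)\le3^z\,\mathbb E\,\mathrm{cost}(P,F)$.*

Together with (2), Lemmas 3.3–3.5 give
$$\frac{\mathrm{FL}_f(P)}{1+c_z}\le f\psi\le32^z\,\mathrm{FL}_f(P),\tag{3}$$
$$\psi\le k+32^z\,\mathrm{OPT}_k(P)/f\quad\text{for every integer }k\ge1,\tag{4}$$
$$\mathrm{OPT}_k(P)\le3^zc_z\,f\psi\quad\text{for every integer }k\ge\psi.\tag{5}$$

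## 3.3 The Streaming Algorithm

Let $r_j=(f2^{-j})^{1/z}$. A point $p$ of class $j$ has $r_j/2<r(p)\le r_j$. Within a ball of radius $r_j/4$, it is therefore killed by any later point of higher class. For good labels this gives the following property.

> (∗) At any time, a ball of radius $r_j/4$ centered at a stream point contains at most $L$ alive points of class $j$.

A tight dominator in $T$ of a point $p\in T$ must be earlier than $p$, since a later one would have killed $p$. For $q\in T$, let $n_j(q)$ be the number of class-$j$ points of $T$ whose *latest* tight dominator in $T$ is $q$. Then
$$\Psi=\sum_{q\in T}\Big(1-\sum_jn_j(q)\Big).$$

**The probe.** Fix $\eta\in(0,1)$ and let $M=\lceil L^4/\eta\rceil$. For each $j<L$, the probe at $q$ keeps a list $\mathcal L_j(q)$ of the later alive points of class at least $j$ in $B(q,r_j/8)$.

If this list has not overflowed, it determines $n_j(q)$. Indeed, it contains every $p\in T$ of class $j$ that $q$ tightly dominates. By the triangle inequality, it also contains every point of $T$ later than $q$ that tightly dominates such a $p$. The probe reports
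$$g(q)=1-\sum_{j:\ \mathcal L_j(q)\text{ has not overflowed}}n_j(q),$$
so $|g(q)|\le LM$.

**Lemma 3.6.** *If the labels are good, then for every $F$,*
$$T_{\max}\le L^2W(F)\qquad\text{and}\qquad0\le\sum_{q\in T}g(q)-\Psi\le\eta W(F).$$

*Proof.* Give each $y\in P$ the weight $\omega(y)=L^2\cdot\mathbf 1[y\in F]+\mathbf 1[y\text{ is far}]$. The total weight is at most $L^2W(F)$.

At any time, assign each alive point $x\in P$ to itself if it is far, and to its nearest center otherwise. This moves $x$ by at most $r(x)/32$. By (∗), a center receives at most $L$ points from each of the $L$ classes. So each $y$ receives at most $\omega(y)$ points, which proves the first claim.

Suppose $q\in P$ and $\mathcal L_j(q)$ overflows. At that moment $B(q,r_j/8)$ contains more than $M$ alive points of $P$ of class at least $j$. The assignment moves each by at most $r_j/32$, so $\omega(B(q,3r_j/16))>M$.

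Call a point $p\in T$ of class $j$ *missed* if it has a tight dominator in $T$ and, for the latest one $q$, the list $\mathcal L_j(q)$ has overflowed. The difference $\sum g(q)-\Psi$ is the number of missed points. A missed point has $\mathrm{dist}(p,q)\le r_j/16$, and hence $\omega(B(p,r_j/4))>M$. By (∗), each $y$ lies in at most $L$ of these balls for a given $j$. So at most $L\cdot\omega(P)/M$ points of each class are missed. The total is at most $L^4W(F)/M\le\eta W(F)$. □

**Proposition 3.7.** *Using $\mathrm{poly}(L/\epsilon)$ points and words, one can estimate $\psi$ within a factor $1\pm\epsilon$, with failure probability at most $2^{-L}$ for each window.*

*Proof.* Let $F^*$ attain $\mathrm{FL}_f(P)$ and let $W=W(F^*)$. One run draws labels and applies Algorithm 1 with $\gamma=\eta/L^2$ and $A=LM$. By Lemmas 2.1, 3.1 and 3.6, its output $Y$ satisfies $|Y-\Psi|\le2\eta W$, except with probability $n^{-7}/100$.

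By (2) and (3), $\mathbb EW\le C\psi$ with $C=32^z(1+c_z)$. The variable $W$ is $|F^*|\ge1$ plus a sum of independent indicators. Hence
$$\mathbb E\Psi^2\le\mathbb EW^2\le(\mathbb EW)^2+\mathbb EW\le2C^2\psi^2.$$

Take $\eta=\epsilon/(40C)$ and average $R=\lceil80C^2/\epsilon^2\rceil$ independent runs. Since $n$ is only an upper bound, we may assume $n\ge R$. By Chebyshev's inequality, the average of $\Psi$ is within $\epsilon\psi/2$ of $\psi$ with probability at least $0.9$. By Markov's inequality, the average of $2\eta W$ is at most $\epsilon\psi/2$ with probability at least $0.9$. So the average of $Y$ is $(1\pm\epsilon)\psi$ with probability at least $3/4$. Return the median of $O(L)$ such averages. □

*Proof of Theorem 1.1.* Part (a) follows from (3) and Proposition 3.7 with accuracy $1/2$.

For part (b), let $C'=3^zc_z$. Use as prices all powers of two from just below $1/(2C'n)$ to just above $4\cdot32^zn\Delta^z/\epsilon$. For each price $f$, maintain an estimate $\hat\psi(f)$ with accuracy $\epsilon/8$. There are $O(L)$ prices and at most $n^2$ windows, so all estimates are accurate with probability at least $1-1/n$.

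Given $k$, let $f^*$ be the smallest price with $\hat\psi(f^*)\le(1+\epsilon/2)k$. By (4), every price $f\ge4\cdot32^z\,\mathrm{OPT}_k(P)/(\epsilon k)$ passes this test, so $f^*$ exists. Return $E_k=2C'f^*k$, or $0$ if this number is less than 1.

We have $\psi(f^*)\le(1+\epsilon)k$, so (5) gives $\mathrm{OPT}_{\lceil(1+\epsilon)k\rceil}(P)\le2C'f^*k$. Non-zero costs are at least 1, so the lower bound on $E_k$ holds. If $f^*$ is the smallest price, then $E_k=0$. Otherwise $f^*/2$ failed the test, so $f^*<8\cdot32^z\,\mathrm{OPT}_k(P)/(\epsilon k)$. This gives the upper bound. □

# 4 Estimating the Minimum Spanning Tree

## 4.1 The Telescope Sum for Components

Let $w=\mathrm{MST}(P)$. For a point set $S$, let $G_r(S)$ be the graph that joins points at distance at most $r$, and let $c_r(S)$ be its number of components. By Kruskal's algorithm, $w=\int_0^\infty(c_s(P)-1)\,ds$.

Call $S$ a *$\sigma$-shadow* of $P$ if every point of either set is within $\sigma$ of the other set. A path in one set can be followed in the other with steps longer by at most $2\sigma$. So for $r\ge2\sigma$,
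$$c_{r+2\sigma}(P)\le c_r(S)\le c_{r-2\sigma}(P).\tag{6}$$

The *scales* are the powers of two in $[1/4,\Delta]$, and there are at most $L$ of them. If $T_r$ is an $(r/8)$-shadow of $P$ for every scale $r$, then
$$w/4\le\sum_rr\,(c_r(T_r)-1)\le4w.\tag{7}$$
Indeed, by (6) the term for $r$ lies between $\frac12\int_{2r}^{4r}(c_s(P)-1)\,ds$ and $4\int_{r/4}^{r/2}(c_s(P)-1)\,ds$. Also $c_s(P)$ is constant on $[0,1)$, so the range $s\ge1/2$ carries at least half of the integral.

Now let $T_r$ be ordered. For $q\in T_r$, consider the graph $G_r$ on the points of $T_r$ later than $q$. Call one of its components *adjacent* to $q$ if it has a point within $r$ of $q$, and let $m(q)$ be the number of adjacent components. Adding the points from last to first gives
$$c_r(T_r)=\sum_{q\in T_r}(1-m(q)).$$

## 4.2 An Offline Estimator

We begin with the packing lemma. Without the crowding assumption, the sum in it could be as large as $w$ times the number of radii, as a long path shows. The proof is in Section B.

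**Lemma 4.1** (Packing). *Let $D\ge1$ and $\lambda\ge2$. Consider at most $L$ radii $r<4\,\mathrm{diam}(P)$, any two of which differ by a factor of at least 2. For each radius $r$, let $N_r\subseteq P$ satisfy $|N_r|\le D(1+w/r)$, and let $U_r\subseteq P$ be $(r/4)$-separated. Suppose that*
$$|N_r\cap B(x,\lambda r)|\ge2^{12}DL^2\lambda\qquad\text{for all }x\in U_r.$$
*Then $\sum_rr|U_r|=O(w\log\lambda)$, with an absolute constant.*

Let $K\ge L$ be a power of two, let $D\ge1$, and put $Q=2^{14}DL^2K$.

**Definition 4.2.** *A* view *of $P$ consists, for every scale $r$, of an ordered $(r/8)$-shadow $T_r$ in which each $q$ has a* range *$h(q)\in\{2,4,8,\dots,K\}$ and a bit $b(q)$. We require the following.*

1. *If a later point of $T_r$ is within $r/2$ of $q$, then $b(q)=1$. If none is within $r$, then $b(q)=0$.*
2. *There is a set $N_r\subseteq P$ with $|N_r|\le D(1+w/r)$ such that $|N_r\cap B(q,3h(q)r)|\ge Q$ whenever $h(q)<K$.*

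Suppose $h(q)\ge4$. Call an adjacent component *short* if it lies in $B(q,(h(q)-1)r)$, and *long* otherwise. Let $\hat m(q)$ be the number of short components, plus 1 if there is a long one. All neighbors of a short component lie in $B(q,h(q)r)$. Hence $\hat m(q)$ can be computed from the later points of $T_r$ in that ball.

If $h(q)=2$, call every adjacent component long and let $\hat m(q)=b(q)$. Finally, set
$$\hat c_r=\sum_{q\in T_r}(1-\hat m(q)).$$

**Proposition 4.3.** *Every view satisfies $w/4\le\sum_rr(\hat c_r-1)\le O(w)$.*

*Proof.* Let $\ell(q)$ be the number of long components of $q$. By the definitions and condition 1,
$$0\le m(q)-\hat m(q)\le(\ell(q)-1)_++\mathbf 1[h(q)=2,\ b(q)=0].\tag{8}$$
The lower bound now follows from (7).

If $r\ge4\,\mathrm{diam}(P)$, then $T_r$ has diameter at most $r/2$, and $\hat m(q)=m(q)$ for all $q$. So it remains to bound the right side of (8), summed over $q$ and over the scales $r<4\,\mathrm{diam}(P)$ with weight $r$.

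*The indicator term.* By condition 1, the points with $h(q)=2$ and $b(q)=0$ are $(r/2)$-separated. Move each to a point of $P$ within $r/8$. The resulting set is $(r/4)$-separated, and by condition 2 it satisfies Lemma 4.1 with $\lambda=8$. This term contributes $O(w)$.

*The long components.* Fix $r$. For $q\in T_r$, let $v(q)$ consist of $q$ and its adjacent components. Equivalently, $v(q)$ is the component of $q$ among $q$ and the later points. Under inclusion these sets form a forest, in which the children of $v(q)$ are the components adjacent to $q$.

Two nodes that are not nested are at distance greater than $r$. Indeed, if $q'$ is later than $q$ and $v(q')$ comes within $r$ of $v(q)$, then $v(q')\subseteq v(q)$.

Fix also $h$, and mark the long components of all $q$ with $h(q)=h$. Restrict the forest to the marked nodes and their ancestors. Its leaves are the minimal marked nodes. In any forest, the sum of $(\text{number of children}-1)_+$ over the nodes is at most the number of leaves. So the number of minimal marked nodes is at least
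$$X_{r,h}:=\sum_{q:\ h(q)=h}(\ell(q)-1)_+.$$

A long component of $q$ contains $h/2$ points that are $r$-separated and lie in $B(q,(h-1)r)$. For $h=2$, take a neighbor of $q$. For $h\ge4$, follow a path in the component from a neighbor of $q$ until it leaves this ball. Each step changes the distance to $q$ by at most $r$. So the path has a point whose distance to $q$ lies in each of the intervals
$$[0,r],\quad(2r,3r],\quad\dots,\quad((h-2)r,(h-1)r].$$

Collect these points from all minimal marked nodes, and move each to a point of $P$ within $r/8$. We obtain an $(r/4)$-separated set $U_{r,h}\subseteq P$ with $X_{r,h}\le(2/h)|U_{r,h}|$. Each of its points is within $hr$ of some $q$ with $h(q)=h$.

For $h<K$, condition 2 lets us apply Lemma 4.1 with $\lambda=4h$. For $h=K$, (1) and $r<4w$ give $r|U_{r,K}|\le8w$. Therefore
$$\sum_h\sum_rrX_{r,h}\le\sum_{h=2,4,8,\dots}\frac2h\,O(w\log4h)+\frac{16Lw}K=O(w).\qquad\square$$

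## 4.3 The Streaming Algorithm

*Proof of Theorem 1.2.* Let $K$ be the least power of two that is at least $L$. Let $D=32L$ and $M=L^2Q$. For each scale $r$ we run Algorithm 1 with the following killing rule and probe.

**The killing rule.** Let $\rho=r/(8L)$. A point is killed by any later point of higher class within distance $\rho$. Let $T_r$ be the set of alive points of the window, in order of arrival.

**The probe.** For each $h\in\{4,8,\dots,K\}$, the probe at $q$ keeps a list of the later alive points in $B(q,hr)$, with capacity $M$. Let $h(q)$ be the largest $h$ whose list has not overflowed, or 2 if there is none. The bit $b(q)$ records whether any point of $B(q,r/2)$ has arrived after $q$. The probe reports $g(q)=1-\hat m(q)\in[-M,M]$.

We show that for good labels this is a view. Start at any point of $P$ and repeatedly move to a point that killed the current one. The class increases at each step. So after fewer than $L$ steps we reach a point of $T_r$ that is within $r/8$ of the start and no earlier than it. Thus $T_r\subseteq P$ is an $(r/8)$-shadow, and condition 1 holds.

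Let $N_r$ be a maximal $(\rho/2)$-separated subset of $P$. By (1), $|N_r|\le D(1+w/r)$. The balls of radius $\rho/2$ around its points cover $P$. By Lemma 2.1, each of these balls contains at most $L^2$ alive points at any time. If $h(q)<K$, the list for $2h(q)$ once held more than $L^2Q$ alive points. Hence $B(q,3h(q)r)$ contains at least $Q$ points of $N_r$, which is condition 2.

The same covering gives $T_{\max}\le L^2D(1+w/r)$. Take $\gamma=1/(32DL^3)$. By Lemma 3.1, we obtain the integer $\hat c_r$ up to error $(1+w/r)/(32L)$. Round the estimate to the nearest integer $\tilde c_r$. If $r\ge w$, then $\tilde c_r=\hat c_r$. If $r<w$, rounding at most doubles the error, so $r|\tilde c_r-\hat c_r|\le w/(8L)$.

By Proposition 4.3, the output $8\sum_rr(\tilde c_r-1)$ lies between $w$ and $O(w)$. A union bound over scales and windows gives failure probability at most $1/n$. Since $M$ and $1/\gamma$ are polynomial in $L$, so is the space. □

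# 5 Concluding Remark

On insertion-only streams, constant-factor estimates of facility location and MST cost need only polylogarithmically many stored points, in every metric space. The same holds for $k$-median and $k$-means with a small slack in $k$. Our one-pass algorithms rely on the arrival order. They are not linear sketches, and the only deletions they support are expirations from a window.

We have not optimized the constants or the exponents of $L$, and both are large. It would be interesting to determine the best approximation constants, and to decide whether the factor $1/\epsilon$ in Theorem 1.1(b) can be removed.

# References

[AMS99] N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. JCSS, 1999.

[BCIS05] M. Bădoiu, A. Czumaj, P. Indyk, C. Sohler. Facility location in sublinear time. ICALP 2005.

[BDM02] B. Babcock, M. Datar, R. Motwani. Sampling from a moving window over streaming data. SODA 2002.

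[BFL+17] V. Braverman, G. Frahling, H. Lang, C. Sohler, L. F. Yang. Clustering high dimensional dynamic data streams. ICML 2017.

[BLLM16] V. Braverman, H. Lang, K. Levin, M. Monemizadeh. Clustering problems on sliding windows. SODA 2016.

[CCJ+23] X. Chen, V. Cohen-Addad, R. Jayaram, A. Levi, E. Waingarten. Streaming Euclidean MST to a constant factor. STOC 2023.

[CFJ+22] A. Czumaj, A. Filtser, S. H.-C. Jiang, R. Krauthgamer, P. Veselý, M. Yang. Streaming facility location in high dimension via geometric hashing. arXiv:2204.02095. Preliminary version in FOCS 2022.

[CGJ+24] A. Czumaj, G. Gao, S. H.-C. Jiang, R. Krauthgamer, P. Veselý. Fully-scalable MPC algorithms for clustering in high dimension. ICALP 2024.

[CJLW22] X. Chen, R. Jayaram, A. Levi, E. Waingarten. New streaming algorithms for high dimensional EMD and MST. STOC 2022.

[CJMM17] G. Cormode, H. Jowhari, M. Monemizadeh, S. Muthukrishnan. The sparse awakens: streaming algorithms for matching size estimation in sparse graphs. ESA 2017.

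[CKT22] Y. Chen, S. Khanna, Z. Tan. Sublinear algorithms and lower bounds for estimating MST and TSP cost in general metrics. arXiv:2203.14798.

[COP03] M. Charikar, L. O'Callaghan, R. Panigrahy. Better streaming algorithms for clustering problems. STOC 2003.

[CRT05] B. Chazelle, R. Rubinfeld, L. Trevisan. Approximating the minimum spanning tree weight in sublinear time. SICOMP, 2005.

[CS09] A. Czumaj, C. Sohler. Estimating the weight of metric minimum spanning trees in sublinear time. SICOMP, 2009.

[CVM22] S. Chakraborty, N. V. Vinodchandran, K. S. Meel. Distinct elements in streams: an algorithm for the (text) book. ESA 2022.

[FIS08] G. Frahling, P. Indyk, C. Sohler. Sampling in dynamic data streams and applications. IJCGA, 2008.

[FS05] G. Frahling, C. Sohler. Coresets in dynamic geometric data streams. STOC 2005.

[Gan05] S. Ganguly. Counting distinct items over update streams. ISAAC 2005.

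[GLS06] J. Gehweiler, C. Lammersen, C. Sohler. A distributed O(1)-approximation algorithm for the uniform facility location problem. SPAA 2006.

[Hei01] J. Heinonen. *Lectures on Analysis on Metric Spaces.* Springer, 2001.

[HSYZ18] W. Hu, Z. Song, L. F. Yang, P. Zhong. Nearly optimal dynamic k-means clustering for high-dimensional data. arXiv:1802.00459.

[Ind04] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.

[JV01] K. Jain, V. Vazirani. Approximation algorithms for metric facility location and k-median problems using the primal-dual schema and Lagrangian relaxation. JACM, 2001.

[KPSW25] S. Khanna, A. Padaki, K. Singal, E. Waingarten. A polynomial space lower bound for diameter estimation in dynamic streams. arXiv:2510.04918.

[MP03] R. Mettu, C. G. Plaxton. The online median problem. SICOMP, 2003.

[PSW26] A. Padaki, K. Singal, E. Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089.

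[WZZ23] D. P. Woodruff, P. Zhong, S. Zhou. Near-optimal k-clustering in the sliding window model. arXiv:2311.00642.

# A Proofs of Sections 2 and 3

*Proof of Lemma 2.1.* A point has class at least $L$ with probability $2^{-L}$. Now fix $B$, $t$ and $j<L$. Scan backwards from time $t$ through the points of $B$ that have class at least $j$. Each has class exactly $j$ with probability $1/2$, independently. The claim fails only if the first $L+1$ of them all have class $j$.

Balls centered at stream points define at most $n^2$ subsets of the stream. The total failure probability is therefore at most
$$(n+n^3L)\,2^{-L}\le2n^3\,2^{-L/2}\le n^{-7}/500.\qquad\square$$

*Proof of Lemma 3.1.* Call a point *chosen* at rate $\pi$ if its coin in step 2 succeeded. Let $\pi^*$ be the largest rate with $\pi^*T_{\max}\le\kappa/2$.

A probe at a position at least $a$ is evicted only if more than $\kappa$ chosen points of the window are alive at once. By a Chernoff bound, this happens at rate $\pi^*$ with probability at most $ne^{-\kappa/6}$. Otherwise the query uses a rate $\pi\ge\pi^*$ and sums over all points of $T$ chosen at that rate.

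If $\pi=1$, the answer is exact. Every other rate $\pi\ge\pi^*$ satisfies $\pi T_{\max}>\kappa/4$. For such a rate, the scaled sum over chosen points is unbiased. Its terms deviate from their means by at most $A/\pi$, and its variance is at most $T_{\max}A^2/\pi$. By Bernstein's inequality, the error exceeds $\gamma T_{\max}$ with probability at most
$$2\exp\left(-\frac{\gamma^2\pi T_{\max}}{3A^2}\right)\le2e^{-4L}.$$
The total failure probability is at most $ne^{-8L}+2(L+1)e^{-4L}\le2^{-L}$. □

*Proof of Lemma 3.4.* In this proof all balls are subsets of $P$. Fix $x\in P$. Let $s$ be the smallest number in $(0,1]$ with $s\,|B(x,(fs)^{1/z})|\ge1$.

If $u_x=u<s$, then $B(x,r(x))$ has fewer than $1/u$ points. In that case $x$ is a leader with probability at least $(1-u)^{1/u-1}\ge1/e$. Hence $\Pr[x\in\Lambda]\ge s/e$.

We now walk from $x$ to a leader. Reveal the labels in $B(x,(fs)^{1/z})$, and let $y_1$ be the point with the smallest one. Given $y_i$, reveal the labels in $B(y_i,r(y_i))$. If none is smaller than $u_{y_i}$, then $y_i$ is a leader and we stop. Otherwise let $y_{i+1}$ be the point of this ball with the smallest label. Put $v_i=u_{y_i}$, and put $v_i=0$ if the walk stopped before step $i$.

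The first ball has at least $1/s$ points, so $\mathbb Ev_1\le s$. When $y_i$ is reached, it has the smallest label revealed so far. Thus $v_{i+1}$ is the minimum of some fresh uniform labels if that minimum is below $v_i$, and is 0 otherwise. Such a minimum has a non-increasing density, so $\mathbb E[v_{i+1}\mid\text{past}]\le v_i/2$. It follows that $\mathbb Ev_i\le2^{1-i}s$.

We have $\mathrm{dist}(x,\Lambda)\le(fs)^{1/z}+\sum_i(fv_i)^{1/z}$. By Minkowski's inequality,
$$\big(\mathbb E\,\mathrm{dist}(x,\Lambda)^z\big)^{1/z}\le(fs)^{1/z}\Big(1+\sum_{i\ge0}2^{-i/z}\Big)\le(2z+1)(fs)^{1/z}.$$
So $\mathbb E\,\mathrm{dist}(x,\Lambda)^z\le c_zf\Pr[x\in\Lambda]$. Summing over $x$ proves the lemma. □

*Proof of Lemma 3.5.* Minimizing the expected cost over distributions with $\mathbb E|F|\le k$ is a linear program with two constraints besides non-negativity. So we may assume that $F=F_1$ with probability $\theta$ and $F=F_2$ otherwise, where $|F_1|\le|F_2|$ and $|F_1|\le k$. Let $C_1,C_2$ be the costs of these sets, and let $\bar C=\theta C_1+(1-\theta)C_2$.

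If $\theta\ge1/2$ or $|F_2|\le k$, one of the two sets is feasible and has probability at least $1/2$. It costs at most $2\bar C$.

Otherwise, choose $|F_1|$ points of $F_2$ that include a nearest point of $F_2$ to each point of $F_1$. Add a uniformly random set of $k-|F_1|$ of the remaining points of $F_2$. Each point of $F_2$ is left out with probability at most $(|F_2|-k)/(|F_2|-|F_1|)\le\theta$.

Consider a point at distances $d_1,d_2$ from $F_1,F_2$. It pays $d_2^z$ if its nearest center in $F_2$ is kept. Otherwise it pays at most $(2d_1+d_2)^z\le3^{z-1}(2d_1^z+d_2^z)$. Since $\theta<1/2$, the expected cost is at most $3^{z-1}(2\theta C_1+C_2)\le3^z\bar C$. □

# B Proof of Lemma 4.1

We use the basic covering theorem [Hei01, Theorem 1.2]. It states that any family of balls of bounded radius in a metric space has a disjoint subfamily whose 5-fold enlargements cover the union of the family.

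**The measure.** Embed $P$ isometrically in $\ell_\infty^{|P|}$. Walking around an MST along straight segments gives a 1-Lipschitz curve $\Gamma:[0,2w]\to\ell_\infty^{|P|}$ through all of $P$. Let $\mu$ be the image of Lebesgue measure under $\Gamma$, plus an atom of mass $r/(5DL)$ at each point of each $N_r$.

Since $r<4w$, we have $|N_r|\le5Dw/r$. So the atoms have total mass at most $w$, and $\mu$ has total mass at most $3w$. The crowding assumption gives
$$\mu(B(x,\lambda r))\ge800L\lambda r\qquad\text{for }x\in U_r.\tag{9}$$

Write $B^\circ$ for an open ball. For a point $y$ of the curve, define its first crowded radius by
$$R(y)=\inf\{\sigma>0:\ \mu(B^\circ(y,\sigma))>320L\sigma\},$$
with $\inf\emptyset=\infty$. Each set $\{y:R(y)<c\}$ is open in the curve.

**Dense points.** Call $x\in U_r$ *dense* if $\mu(B(x,r/8))\ge Lr$. For fixed $r$ these balls are disjoint, so there are at most $3w/(Lr)$ dense points. Over all radii, they contribute at most $3w$ to $\sum_rr|U_r|$.

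**The other points.** If $x\in U_r$ is not dense, consider the closed set
$$I_{r,x}=\{\tau\in[0,2w]:\ \mathrm{dist}(\Gamma(\tau),x)\le r/16\ \text{ and }\ R(\Gamma(\tau))\ge r/16\}.$$
We claim that it has Lebesgue measure at least $r/32$.

Let $Z$ be the set of curve points $y\in B(x,r/16)$ with $R(y)<r/16$. Each $y\in Z$ is the center of an open ball of some radius $\sigma<r/16$ and mass greater than $320L\sigma$. This ball lies in $B(x,r/8)$. Take a disjoint subfamily as in the covering theorem. It is countable because each ball has positive mass. As $x$ is not dense, its radii sum to at most $r/320$.

The enlarged balls cover $Z$. So the distances from $x$ to the points of $Z$ are covered by intervals of total length at most $10\cdot r/320=r/32$.

The curve passes through $x$ and through a point at distance at least $\mathrm{diam}(P)/2>r/8$ from $x$. Hence the 1-Lipschitz function $\tau\mapsto\mathrm{dist}(\Gamma(\tau),x)$ takes every value in $[0,r/16]$. Every such value outside the intervals above is taken on $I_{r,x}$. These values have measure at least $r/32$. A 1-Lipschitz function does not increase measure, so the claim follows.

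**Charging.** For fixed $r$ the sets $I_{r,x}$ are disjoint, because $U_r$ is $(r/4)$-separated. Let $\tau\in I_{r,x}$. The ball $B^\circ(\Gamma(\tau),2\lambda r)$ contains $B(x,\lambda r)$, so by (9) its mass exceeds $320L\cdot2\lambda r$. Therefore
$$r/16\le R(\Gamma(\tau))\le2\lambda r.$$
A given $\tau$ satisfies this for at most $\log_2\lambda+6$ of the radii. The measures of all the sets $I_{r,x}$ thus sum to at most $2w(\log_2\lambda+6)$. We conclude that
$$\sum_rr|U_r|\le3w+64w(\log_2\lambda+6).\qquad\square$$

# C Proof of Theorem 1.3

As in [BFL+17], the stream never deletes an absent point or inserts a present one. Let $P\subseteq[\Delta]^d$ be the final set and let $w=\mathrm{MST}(P)$. Define $L$ and the scales with $\Delta^d$ in place of $n$ and $2d\Delta$ in place of $\Delta$. Then $L=O(d\log\Delta)$.

We use the K-Set structure of [Gan05]. With capacity $M$, it processes insertions and deletions of items. At the end it decides whether at most $M$ distinct items remain, and if so returns them. Its space is $M$ times a polynomial in the logarithms of $M$, the universe size, the counts and the inverse error probability. We make the error small enough for a union bound over all instances.

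## C.1 Cells and Sampling

Fix $\eta\le1/8$ and a set of at most $L/\eta$ radii. For each radius $r$, take a grid whose side $\sigma$ is the largest power of two with $\sigma\sqrt d\le\eta r$. If $\sigma\ge1$, shift it by a uniformly random vector in $\{0,\dots,\sigma-1\}^d$. Represent each cell by its lowest corner.

Let $T_r$ be the set of non-empty cells, in lexicographic order. It is an $\eta r$-shadow of $P$. Let $N_r$ contain one point of $P$ from each non-empty cell.

The ends of an MST edge $e$ lie in different cells with probability at most $\|e\|_1/\sigma$. Also $|T_r|-1$ is at most the number of such edges. Hence $\mathbb E|T_r|-1\le2dw/(\eta r)$. By Markov's inequality, with probability at least $0.99$,
$$|T_r|\le1+Dw/r\quad\text{for all }r,\qquad\text{where }D=200dL/\eta^2.$$
We assume this from now on.

The first pass samples cells. For each rate $\pi\in\{1,\frac12,\dots,2^{-L}\}$, a pairwise independent hash function keeps each cell with probability $\pi$. The kept cells go to a K-Set of capacity $\kappa$. We use the largest rate at which at most $\kappa$ non-empty cells are kept.

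Let $g:T_r\to[-A,A]$ be any function that does not depend on the hashing. As in Lemma 3.1, but with Chebyshev's inequality, the sample estimates $\sum_{q\in T_r}g(q)$ within $\gamma|T_r|$, except with probability $O(LA^2/(\gamma^2\kappa))$. Take $\gamma=\eta/(4DL)$. Then a capacity $\kappa=\mathrm{poly}(AdL/\eta)$ suffices for all radii with probability at least $0.99$. Our sums are integers. After rounding as in Section 4.3, the error at radius $r$ is at most $\eta w/(Lr)$.

In the second pass, for each sampled $q$ and each $h\in\{4,8,\dots,K\}$, a K-Set of capacity $Q=2^{14}DL^2K$ collects $T_r\cap B(q,hr)$. Let $h(q)$ be the largest $h$ for which this set has at most $Q$ cells, or 2 if there is none. Condition 2 of Definition 4.2 then holds.

## C.2 Two Passes

Use the scales as radii, with $\eta=1/8$ and $K$ as in Section 4.3. In the second pass, one more counter determines whether a later non-empty cell is within $r/2$ of $q$. Let this be $b(q)$. We now have a view, and we can evaluate $1-\hat m(q)$ at every sampled cell. The total sampling error is at most $w/8$, so Proposition 4.3 gives an $O(1)$-approximation. This proves the theorem for all $\alpha$ below any fixed constant.

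## C.3 More Passes

Let $\beta\ge2$ be the largest power of two that is less than $\alpha$. Put $\eta=1/(8\beta)$, and let $K$ be the least power of two that is at least $\beta L$. Use the radii $2^{i/\beta}\in[1/4,2d\Delta]$, $i\in\mathbb Z$. They split into $\beta$ families, each consisting of at most $L$ radii with consecutive ratio 2. By (6) and the integral formula for $w$,
$$\tfrac14\big(c_{1/4}(T_{1/4})-1\big)+(2^{1/\beta}-1)\sum_rr\big(c_r(T_r)-1\big)=(1\pm O(1/\beta))\,w.\tag{10}$$

In passes $2,\dots,\beta+1$, we also run a breadth-first search in $G_r(T_r)$ from each sampled $q$. Each pass finds one layer using a K-Set, and we abandon the search once it exceeds $Q$ cells. We thus learn the whole component $\mathcal C$ of $q$ in either of two cases:

- (i) $h(q)\ge4$ and $\mathcal C\subseteq B(q,(h(q)-1)r)$;
- (ii) $|\mathcal C|\le Q$ and every cell of $\mathcal C$ is fewer than $\beta$ hops from $q$.

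Let $g(q)=1$ if one of these cases holds and $q$ is the first cell of $\mathcal C$. Let $g(q)=0$ otherwise. Then $\sum_qg(q)=c_r(T_r)-X_r$, where $X_r$ is the number of missed components. At $r=1/4$ all components are single cells, so $X_{1/4}=0$.

At most $Dw/(rQ)$ components have more than $Q$ cells. Let $\mathcal C$ be any other missed component, with first cell $q$. It contains a shortest path of $\beta$ edges starting at $q$. In particular $G_r(T_r)$ is not complete, so $r<4\,\mathrm{diam}(P)$.

Put $h'=\max(h(q),\beta)$. Then $\mathcal C$ contains $h'/2$ cells that are $r$-separated and lie in $B(q,(h'-1)r)$. If $h'=\beta$, take the vertices numbered $0,2,\dots,\beta-2$ on the shortest path. Otherwise use a path that leaves this ball, as in Proposition 4.3. Such a path exists because (i) fails.

Group these components by $h'$, and move the selected cells to points of $P$ within $\eta r$. Distinct components are more than $r$ apart, so each group gives an $(r/4)$-separated set. For $h'<K$ apply Lemma 4.1 with $\lambda=4h'$, and for $h'=K$ apply (1). Within one family of radii, with $h'$ ranging over powers of two,
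$$\sum_rrX_r\le\frac{LDw}Q+\sum_{h'\ge\beta}\frac2{h'}\,O(w\log4h')+\frac{16Lw}K=O\Big(\frac{w\log\beta}\beta\Big).$$

There are $\beta$ families, and $2^{1/\beta}-1\le1/\beta$. So replacing each $c_r(T_r)$ in (10) by our estimate of $\sum_qg(q)$ changes the value by $O(w\log\beta/\beta)$, including a sampling error of $O(\eta w)$. Once $\alpha$ exceeds a constant, rescaling gives a $(1+O(\log\alpha/\alpha))$-approximation. All capacities, and the number of K-Sets, are $\mathrm{poly}(\alpha d\log\Delta)$. □
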